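\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{notation}[equation]{Notation}
\newtheorem{rem}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\g}{\mathfrak{g}}\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fh}{\mathfrak{h}}\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}\newcommand{\fq}{\mathfrak{q}}
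\newcommand{\tg}{\widetilde{\mathfrak{g}}}
\newcommand{\X}{\mathbf{X}}\newcommand{\Y}{\mathbf{Y}}
\newcommand{\Cas}{\mathsf{C}}
\newcommand{\coh}{\operatorname{H}}\newcommand{\gr}{\operatorname{gr}}
\newcommand{\SL}{\operatorname{SL}}\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Spec}{\operatorname{Spec}}\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Differential Operators on Horospherical Spaces]
{Differential Operators and Cohomology Groups on Horospherical Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a complex semisimple group and $S$ any closed subgroup
containing a maximal unipotent subgroup $U$. We prove that
$\coh^*(G/S,\cO_{G/S})$ is a multiplicity free semisimple module of finite
length over the ring of differential operators $\cD(G/S)$, and we identify
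its summands. The case $S=U$ is due to Levasseur and Stafford. The main step
is to show that, for every parabolic subgroup $P$, the ring $\cD(G/[P,P])$
is simple, noetherian and depends only on the Levi factor of $P$.

We also prove the conjecture of Levasseur and Stafford on generators of
$\cD(G/U)$, and give a criterion for $\cD(G/S)$ to be simple when $G/S$ is
quasi-affine. Simplicity can fail. This disproves the conjecture that the
invariants of a reductive group acting on a vector space always have a simple
ring of differential operators.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a connected, simply connected, semisimple algebraic group over
$\C$, with Lie algebra $\g$, Weyl group $W$ and maximal unipotent subgroup
$U$. A homogeneous space $G/S$ is \emph{horospherical} if $S\supseteq U$.
The largest such space is the basic affine space $\X=G/U$, and for it
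Levasseur and Stafford \cite[Theorem~1.2]{LS} proved that
\begin{equation}\label{LS-thm}
\coh^*(\X,\cO_\X)\ \cong\ \cD(\X)/\cD(\X)\g\ \cong\
\bigoplus_{w\in W}\cO(\X)^w
\end{equation}
is a direct sum of nonisomorphic simple $\cD(\X)$-modules. Here $\cO(\X)^w$
is the twist of $\cO(\X)$ by the automorphism $F_w$ of $\cD(\X)$ studied by
Bezrukavnikov, Braverman and Positselskii \cite{BBP}; see \cite{GK,GR} for
later work on these automorphisms. For the other quasi-affine horospherical
spaces, which are the open orbits in S-varieties, it is shown in
\cite[Corollary~1.4]{LS} that $\coh^0$ is simple.

The purpose of this paper is to describe the whole cohomology for every
horospherical space. The basic case is $\X_P=G/[P,P]$, where $P$ is a
parabolic subgroup. The role of $W$ is then played by the finite set $\cP$
of parabolic subgroups that share a given Levi factor $L$ with $P$.

The $F_w$ are built from Fourier transforms along fibrations of $G/U$ by
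punctured planes, and a general $\X_P$ has no such fibrations. Over a local
field, Braverman and Kazhdan \cite{BK} nevertheless constructed intertwining
operators between the spaces $L^2(\X_Q)$, $Q\in\cP$. Algebraic analogues have
recently appeared in special cases. For a maximal parabolic subgroup of a
simple group not of type $\mathsf E$ or $\mathsf F$, Hsu \cite{Hs} uses
harmonic analysis to identify $\cD(\X_P)$ with the ring attached to the
opposite parabolic. He shows that it is simple, noetherian and generated by
functions and their transforms. Even quadric cones are also treated in
\cite{Sl}. For $G=\SL(n)$, Grantcharov and Slipper \cite{GS} construct
isomorphisms between the commutative rings $\cO(T^*\X_Q)$ and expect that
these can be quantized; the geometry of such rings is studied in \cite{FL}.
The following result, which collects Theorems~\ref{fourier}, \ref{structure}
and~\ref{generation}, places no restriction on $G$ or $P$.

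\begin{thm}\label{intro-structure}
Let $P$ be a parabolic subgroup of $G$. Then:
\begin{enumerate}
\item for each $Q\in\cP$ there is an algebra isomorphism
$F_Q:\cD(\X_P)\to\cD(\X_Q)$ compatible with the maps from $\g$;
\item $\cD(\X_P)$ is a simple noetherian domain, and it is
Auslander--Gorenstein and Cohen--Macaulay;
\item $\cD(\X_P)$ is generated by the subalgebras $F_Q^{-1}(\cO(\X_Q))$,
for $Q\in\cP$.
\end{enumerate}
\end{thm}

For a Borel subgroup, part (3) is the conjecture stated at the end of
\cite[Section~3]{LS}. Part (1) makes each $\cO(\X_Q)$ into a
$\cD(\X_P)$-module, and these modules replace the twists in \eqref{LS-thm}.
Write $\ell(P,Q)=\dim P/(P\cap Q)$.

\begin{thm}\label{intro-cohom}\emph{[Theorem~\ref{cohomX}]}
The $\cD(\X_P)$-modules $\cO(\X_Q)$, $Q\in\cP$, are simple and pairwise
nonisomorphic. Moreover,
\[
\coh^i(\X_P,\cO_{\X_P})\cong\bigoplus_{\ell(P,Q)=i}\cO(\X_Q)
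\quad\text{and}\quad
\coh^*(\X_P,\cO_{\X_P})\cong\cD(\X_P)/\cD(\X_P)\g .
\]
\end{thm}

Now let $\Y=G/S$ be an arbitrary horospherical space; $S$ may be disconnected
and $\Y$ need not be quasi-affine. The normalizer $P$ of $S$ is parabolic and
$[P,P]\subseteq S$ (see \cite[Section~7]{Ti}). Thus $\Y=\X_P/T$ for the
diagonalizable group $T=S/[P,P]$. Let $\Xi$ be the character group of $P/S$
and let $\rho_Q$ be the half sum of the roots in the unipotent radical of $Q$.
A superscript $\lambda$ denotes a weight space for the right action of $L$.
Our main result is:

\begin{thm}\label{intro-main}\emph{[Theorems~\ref{surj} and~\ref{cohomY}]}
Let $\Y$ be a horospherical space.
\begin{enumerate}
\item The restriction map $\cD(\X_P)^T\to\cD(\Y)$ is surjective, and $\cD(\Y)$
is a finitely generated noetherian domain.
\item $\coh^i(\Y,\cO_\Y)\cong\bigoplus_{\ell(P,Q)=i}N_Q$ as $\cD(\Y)$-modules,
where
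\[
N_Q=\bigoplus\bigl\{\cO(\X_Q)^\lambda:\lambda\in\rho_P-\rho_Q+\Xi\bigr\}.
\]
\item The nonzero $N_Q$ are simple and pairwise nonisomorphic.
\end{enumerate}
\end{thm}

We also compute $\cD(\Y)/\cD(\Y)\g$, which in this generality can differ from
$\coh^*(\Y,\cO_\Y)$. Some hypothesis on $S$ is needed for semisimplicity, even
of $\coh^0$ (see Remark~\ref{sharp}).

It remains to ask whether $\cD(\Y)$ is simple when $\Y$ is quasi-affine.
Theorem~\ref{criterion} gives a necessary and sufficient condition, which holds
whenever the canonical bundle of $\Y$ has finite order. It does not always
hold, and this has a consequence for invariant theory. Levasseur and Stafford
\cite{LS0} asked whether $\cD(\cO(V)^K)$ is simple for every finite dimensional
representation $V$ of a reductive group $K$. A positive answer is
\cite[Conjecture~1.1]{SV}; see also \cite{JS}. It is known for finite groups,
for tori \cite{MV} and for the classical rings of invariants \cite{LS0}, as well
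as for linearly reductive groups in positive characteristic \cite{SV}. Over $\C$
the conjecture is false.

\begin{thm}\label{intro-counter}\emph{[Theorem~\ref{counter}]}
There is a $14$-dimensional representation $V$ of
$K=\SL(2)\times(\C^\times)^3$ such that $\cD(\cO(V)^K)$ has a one dimensional
module. In particular, this ring is not simple.
\end{thm}

The proof of Theorem~\ref{intro-counter} is a short computation with the
Borel--Weil--Bott theorem and does not depend on the other results.

\section{Preliminaries}\label{prelim}

This section sets up notation and collects the facts about operators of weight
zero on which the later arguments rest.

Fix a maximal torus $H$ and a Levi subgroup $L\supseteq H$ of $G$, and let
$(\,,\,)$ be the bilinear form on $\fh^*$ given by the Killing form. Fix
positive roots $\Delta_L^+$ for $L$, with half sum $\rho_L$. Let $\Lambda$ be the
character group of the torus $A=L/[L,L]$; it consists of the weights orthogonal
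to $\Delta_L^+$. Put $\fa^*=\C\Lambda$.

Let $\cP$ be the set of parabolic subgroups with Levi factor $L$. For $P\in\cP$,
write $\overline P$ for the opposite parabolic, $\Delta_P$ for the roots of the
unipotent radical and $\rho_P$ for their half sum. Then $\Delta_P\cup\Delta_L^+$
is a positive system with half sum $\rho=\rho_P+\rho_L$, and $(\rho,\rho)$ does
not depend on $P$. Note that $\rho_P-\rho_Q\in\Lambda$ and
$\ell(P,Q)=|\Delta_P\smallsetminus\Delta_Q|$. The closed \emph{chambers}
\[
C_P=\{x\in\R\Lambda:(x,\alpha)\ge0\text{ for all }\alpha\in\Delta_P\}
\]
cover $\R\Lambda$ and have disjoint interiors, and $\rho_P$ is interior to
$C_P$. The monoid $\Lambda_P^+=\Lambda\cap C_P$ is generated by fundamental
weights $\varpi_1,\dots,\varpi_r$, which form a basis of $\Lambda$. For
$\mu\in\Lambda$, let $V(\mu)$ be the irreducible $G$-module with extremal weight
$\mu$, and let $v_\mu\ne0$ be a vector of that weight. Thus
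$V(\mu)^*\cong V(-\mu)$.

The variety $\X_P=G/[P,P]$ is quasi-affine and $\varphi:\X_P\to G/P$ is a Zariski
locally trivial principal $A$-bundle. Set $\cO_P=\cO(\X_P)$ and
$\cD_P=\cD(\X_P)$. The domain $\cD_P$ acts faithfully on $\cO_P$, and the
differential of the $G$-action on $\cD_P$ is the commutator with $\g$. A function
has \emph{weight} $\lambda$ if $f(ya)=\lambda(a)f(y)$ for $a\in A$. This gives a
decomposition $\varphi_*\cO_{\X_P}=\bigoplus_{\lambda\in\Lambda}\cL(\lambda)$ into
line bundles, and
\[
\cO_P=\bigoplus_{\lambda\in\Lambda_P^+}\cO_P^\lambda,\qquad
\cO_P^\lambda\cong V(\lambda)^*,\qquad
\cO_P^\lambda\cO_P^\mu=\cO_P^{\lambda+\mu}.
\]
Since $\varphi$ is affine,
$\coh^i(\X_P,\cO_{\X_P})=\bigoplus_\lambda\coh^i(G/P,\cL(\lambda))$. This is a
$\cD_P$-module on which $\g$ acts by the differential of the $G$-action (see
\cite[Section~4]{LS}). If $\lambda\in\Lambda_Q^+$, then $\lambda+\rho_Q+\rho_L$ is
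strictly dominant for $\Delta_Q\cup\Delta_L^+$, and so the Borel--Weil--Bott
theorem gives
\begin{equation}\label{bott}
\coh^i\bigl(G/P,\cL(\lambda+\rho_Q-\rho_P)\bigr)\cong
\begin{cases}V(\lambda)^*&\text{if }i=\ell(P,Q),\\ 0&\text{otherwise.}\end{cases}
\end{equation}

\begin{notation}
Let $Z=\cO(\fa^*)$, with field of fractions $\K$, and let $\fm_x\subset Z$ be the
maximal ideal of $x\in\fa^*$. We embed $Z$ in $\cD_P$ by letting $z$ act on
functions of weight $\lambda$ as the scalar $z(\lambda+\rho_P)$. Together with the
action of $\g$, this gives a homomorphism from $\cU=U(\g)\otimes Z$ to $\cD_P$.
\end{notation}

We have $\cD_P=\bigoplus_{\mu\in\Lambda}\cD_P^\mu$, where $\cD_P^\mu$ raises
weights by $\mu$. For $d\in\cD_P^\mu$ and $z\in Z$ one has $zd=d\,\tau_\mu(z)$,
where $\tau_\mu(z)(x)=z(x+\mu)$. Hence $Z\smallsetminus\{0\}$ is an Ore set. We
write $\cD_{P,\K}=\bigoplus_\mu\cD^\mu_{P,\K}$ for the localization.

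Let $\cE^\mu$ be the weight $\mu$ part of $\varphi_*\cD_{\X_P}$. If
$\varphi^{-1}\Omega\cong\Omega\times A$ for a nonempty affine open set
$\Omega\subseteq G/P$, then $\cE^\mu(\Omega)=t^\mu(\cD(\Omega)\otimes Z)$, where
$t^\mu$ is the character $\mu$ of $A$. So $d\in\cD_P^\mu$ can be written as
$t^\mu\widehat d$ for a polynomial map $\widehat d:\fa^*\to\cD(\Omega)$, and
\begin{equation}\label{local}
\widehat{ed}(x)=\widehat e(x+\mu)\,\widehat d(x)
\qquad\text{for }e\in\cD_P^\nu,\ d\in\cD_P^\mu .
\end{equation}
Say that $d$ \emph{vanishes at $x$} if $\widehat d(x)=0$, that is, if
$d\in\cE^\mu(\Omega)\fm_x$. For $0\ne d\in\cD^\mu_{P,\K}$, define the
\emph{content} $c_P(d)\in\K^\times/\C^\times$ to be the greatest common divisor of
the coefficients of $d$ in a basis of the free right $Z$-module $\cE^\mu(\Omega)$.
Neither notion changes when $\Omega$ is shrunk, so neither depends on $\Omega$.
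Nonzero functions have content $1$. Since $\cD(\Omega)\otimes Z/(p)$ is a domain
for every irreducible $p\in Z$, we have
\begin{equation}\label{content}
d\in\cD_P^\mu\iff c_P(d)\in Z,\qquad\quad
c_P(ed)=\tau_\mu(c_P(e))\,c_P(d).
\end{equation}

Finally, put $\tg_P=(T^*\X_P)/A=G\times^P[\fp,\fp]^\perp$. Taking symbols embeds
$\gr\cD_P^\mu$ in $\coh^0(\tg_P,\cL(\mu))$. The moment map
$m:\tg_P\to\g^*\times\fa^*=\Spec\gr\cU$ is proper. The fibre of $\tg_P$ over
$0\in\fa^*$ is $T^*(G/P)$, and $m$ is generically finite on it by Richardson's
theorem. The Grauert--Riemenschneider theorem therefore shows that the symmetric
powers of the tangent bundle of $G/P$ have no higher cohomology. For these facts
see \cite{BoB}. Most of the next lemma is also standard.

\begin{lem}\label{basic}
Let $P\in\cP$ and $\mu\in\Lambda$.
\begin{enumerate}
\item $\cD_P^\mu$ is a finitely generated $\cU$-module on either side, and its
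$G$-isotypic components are finitely generated over $Z$. Also $\cD_P^G=Z$.
\item For some $0\ne z\in Z$, the image of $\cU$ contains $z\cD_P^0$.
\item The kernel of $\cU\to\cD_P^0$ is independent of $P$.
\item $\gr\cD_P^0=\cO(\tg_P)$. If $\fq\subset Z$ is the ideal of an affine linear
subspace of $\fa^*$, then $\coh^0(G/P,\cE^0/\cE^0\fq)=\cD_P^0/\cD_P^0\fq$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\fa^*_{\rm reg}$ be the set of $x$ with $(x,\alpha)\ne0$ for all
$\alpha\in\Delta_P$. Over this set $\tg_P$ is $G/L\times\fa^*_{\rm reg}$ and, up to
sign, $m(gL,x)=(gx,x)$. This is a proper injective immersion into
$\g^*\times\fa^*_{\rm reg}$, hence a closed embedding.

(1) The description just given shows that $\cO(\tg_P)^G=\gr Z$ and that $\cL(\mu)$
has no nonzero invariant section on $\tg_P$ when $\mu\ne0$. Thus $\cD_P^G=Z$. By
properness, $\coh^0(\tg_P,\cL(\mu))$ is finitely generated over $\gr\cU$, and so
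over the affine algebra $\cO(\tg_P)$. Its isotypic components are therefore
finitely generated over $\cO(\tg_P)^G$. Both finiteness properties pass to
$\gr\cD_P^\mu$ and then to $\cD_P^\mu$.

(2) Let $N$ be the cokernel of $\cU\to\cD_P^0$. Then $\gr N$ is a subquotient of
the cokernel of $\gr\cU\to\cO(\tg_P)$, which is torsion over $\gr Z$ by the first
paragraph. Each isotypic component of $N$ has the same rank as its associated
graded module, so $N$ is $Z$-torsion. Now use that $N$ is finitely generated over
$\cU$ and that $Z$ is central in $\cU$.

(3) By \eqref{bott}, the $\cU$-module $\cO_Q$ embeds in the $\cD_P$-module
$\coh^*(\X_P,\cO_{\X_P})$. So an element of $\cU$ that is zero in $\cD_P$ kills
$\cO_Q$ and is zero in $\cD_Q$.

(4) Each graded piece of $\cE^0/\cE^0\fq$ for the order filtration is an iterated
extension of symmetric powers of the tangent bundle of $G/P$. Hence neither this
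sheaf nor the terms of its filtration have higher cohomology. The case $\fq=0$
gives the first claim. The second follows by imposing the linear equations that
generate $\fq$ one at a time.
\end{proof}

\section{The structure of $\cD(G/[P,P])$}\label{struct}

In this section we prove Theorem~\ref{intro-structure}. In place of Fourier
transforms we use the Casimir element $\Cas\in U(\g)$ to split off one factor of a
filtered vector bundle. That device is the one used in the localization theorem
\cite{BeB}, and the positivity in Lemma~\ref{casimir}(2) is that of Vogan's weakly
fair range \cite{Vo}.

Fix $\mu\in\Lambda$ and a basis of $V=V(\mu)$. We regard elements of
$V\otimes\cD_P$ as columns and elements of $V^*\otimes\cD_P$ as rows. Let
$\Cas_V\in\End(V)\otimes U(\g)$ be the image of $\Cas$ under the coproduct. Let
$\nu_1,\dots,\nu_n$ be the highest weights, with multiplicity, of the $L$-module
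$V^*$. The line $\C v_\mu$ is $L$-stable, because $\mu\pm\alpha$ is longer than
$\mu$ for $\alpha\in\Delta_L^+$. So exactly one $\nu_j$ equals $-\mu$. Set
$\chi(x)=(x+\rho_L,x+\rho_L)-(\rho,\rho)$ for $x\in\fh^*$, define $\omega_j\in Z$ by
$\omega_j(x)=\chi(x+\nu_j)$, and put
\[
\theta=\prod_{\nu_j\ne-\mu}(\omega_j-\Cas_V),\qquad
s_\mu(x)=\prod_{\nu_j\ne-\mu}\bigl(\chi(x+\mu+\nu_j)-\chi(x)\bigr).
\]
Neither $\theta\in\End(V)\otimes\cU$ nor $s_\mu\in Z$ depends on $P$.

\begin{lem}\label{casimir}
{\rm(1)} For each $P\in\cP$ there are $G$-invariant elements
$\iota_P\in V\otimes\cD_P^\mu$ and $\pi_P\in V^*\otimes\cD_P^{-\mu}$ such that
$\iota_P\pi_P=\theta$ and $\pi_P\iota_P=s_\mu$. If $\mu\in\Lambda_P^+$, one may take
for $\iota_P$ the function $g\mapsto gv_\mu$, whose entries form a basis of
$\cO_P^\mu$.

{\rm(2)} $s_\mu$ is a product of factors $l+c$, where $c>0$ and $l$ is a real linear
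form such that $l(\mu)>0$ and $l\ge0$ on every chamber containing $\mu$.
\end{lem}

\begin{proof}
(1) Choose a composition series $0=V_0\subset\dots\subset V_n=V$ for $P$ and number
the $\nu_j$ so that $(V_j/V_{j-1})^*$ has highest weight $\nu_j$. Let $\nu_k=-\mu$.
Let $\cV_j\subseteq V\otimes\cO_{\X_P}$ be the equivariant subbundle with fibre
$gV_j$ at $g$. The sections of $\cV_j/\cV_{j-1}$ of weight $\lambda$ are those of the
irreducible homogeneous bundle on $G/P$ whose dual fibre has highest weight
$\lambda+\nu_j$. On these $\Cas$ acts by $\chi(\lambda+\rho_P+\nu_j)$. Hence
$(\omega_j-\Cas_V)\cV_j\subseteq\cV_{j-1}$.

The invariant section $g\mapsto gv_\mu$, which has weight $\mu$, identifies
$\cV_k/\cV_{k-1}$ with $\cO_{\X_P}$. The operator $\prod_{j>k}(\omega_j-\Cas_V)$ maps
$\cV_n$ into $\cV_k$, and so induces $\pi_P:\cV_n\to\cO_{\X_P}$. The operator
$\prod_{j<k}(\omega_j-\Cas_V)$ kills $\cV_{k-1}$, and so induces
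$\iota_P:\cO_{\X_P}\to\cV_n$. These are equivariant differential operators of
weights $-\mu$ and $\mu$, and $\iota_P\pi_P=\theta$. The composite $\pi_P\iota_P$ is
the operator induced by $\theta$ on $\cV_k/\cV_{k-1}$, namely
$\prod_{j\ne k}\tau_\mu(\omega_j-\omega_k)=s_\mu$. If $\mu\in\Lambda_P^+$, we may take
$k=1$.

(2) With $\zeta=\mu+\nu_j\ne0$, the corresponding factor is
$2(x,\zeta)+(\zeta,\zeta+2\rho_L)$. The constant is positive since $\zeta$ is
dominant for $L$. We have $(\mu,\zeta)>0$ since $\nu_j\ne-\mu$ is no longer than
$\mu$. If $\mu\in C_Q$, then $\mu$ is the highest weight of $V$ for
$\Delta_Q\cup\Delta_L^+$. So $\zeta$ is a sum of roots from that set, and
$(x,\zeta)\ge0$ on $C_Q$.
\end{proof}

Independence statements like Steps 1 and 2 of the next proof are familiar for
quantized symplectic resolutions and their translation bimodules; compare
\cite{BPW,BL}. We give a direct argument, which also controls the multiplication.

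\begin{thm}\label{fourier}
For $P,Q\in\cP$ there is an algebra isomorphism $\cD_P\to\cD_Q$ that is compatible
with the maps from $\cU$. It is $G$-equivariant and preserves weights.
\end{thm}

\begin{proof}
\emph{Step 1: weight zero.} By Lemma~\ref{basic}(2,3), both $\cD^0_{P,\K}$ and
$\cD^0_{Q,\K}$ identify with the same quotient $\cA$ of $U(\g)\otimes\K$. It is a
noetherian domain with centre $\cA^G=\K$. Let $0\ne a\in\cD_P^0$ and take $z$ from
Lemma~\ref{basic}(2). Then $za^n\in\cD_Q^0$, and so $z\,c_Q(a)^n\in Z$, for every
$n$. Hence $c_Q(a)\in Z$ and $a\in\cD_Q^0$. By symmetry $\cD_P^0=\cD_Q^0$. It follows
from \eqref{content} that $c_P=c_Q$ on $\cA\smallsetminus\{0\}$.

\emph{Step 2: weight $\mu$.} Any $d\in\cD^\mu_{P,\K}$ equals $u\iota_P$ for a row $u$
with entries in $\cA$, for instance $u=ds_\mu^{-1}\pi_P$. Moreover $u\iota_P=0$ if and
only if $u\theta=0$, because $\theta=\iota_P\pi_P$ and $\theta\iota_P=\iota_Ps_\mu$.
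The same holds for $Q$. Therefore
\[
\phi_\mu:\cD^\mu_{P,\K}\longrightarrow\cD^\mu_{Q,\K},\qquad
u\iota_P\mapsto u\iota_Q,
\]
is a well defined, $G$-equivariant isomorphism of left $\cA$-modules. Since
$d\xi=\xi d-[\xi,d]$ for $\xi\in\g$ and $dz=\tau_{-\mu}(z)d$ for $z\in\K$, it is an
isomorphism of $\cA$-bimodules.

Given nonzero $d,d'\in\cD^\mu_{P,\K}$, pick $0\ne e\in\cD_P^{-\mu}$. The Ore condition
gives nonzero $a,a'\in\cA$ with $ade=a'd'e$. Then $ad=a'd'$ and
$a\phi_\mu(d)=a'\phi_\mu(d')$. By \eqref{content} and Step 1, the ratio
$c_Q(\phi_\mu(d))/c_P(d)$ is thus independent of $d$. After multiplying $\phi_\mu$ on
the right by an element of $\K^\times$, we may assume that it preserves contents.
Then $\phi_\mu(\cD_P^\mu)=\cD_Q^\mu$. We take $\phi_0$ to be the identity.

\emph{Step 3: products.} As $s_\mu$ is a unit of $\cA$ for every $\mu$, the rings
$\cD_{P,\K}$ and $\cD_{Q,\K}$ are strongly graded. So their components are invertible
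$\cA$-bimodules, and multiplication identifies the tensor product of the components
of weights $\mu$ and $\nu$ with that of weight $\mu+\nu$. An automorphism of an
invertible bimodule is multiplication by a central unit. Hence
\[
\phi_\mu(d)\phi_\nu(e)=\phi_{\mu+\nu}(de)\,\kappa(\mu,\nu)
\qquad(d\in\cD_P^\mu,\ e\in\cD_P^\nu)
\]
for some $\kappa(\mu,\nu)\in\K^\times$. Comparing contents shows that
$\kappa(\mu,\nu)\in\C^\times$. By associativity $\kappa$ is a $2$-cocycle on $\Lambda$,
so $\kappa(\mu,\nu)/\kappa(\nu,\mu)$ is a bicharacter.

For $\mu,\nu\in\Lambda_P^+$, take $d$ and $e$ to be nonzero functions. Then $de=ed$,
while $\phi_\mu(d)\phi_\nu(e)$ and $\phi_\nu(e)\phi_\mu(d)$ have the same principal
symbol. So the bicharacter is trivial on $\Lambda_P^+$, and hence on $\Lambda$. The
central extension of $\Lambda$ defined by $\kappa$ is therefore abelian, and it splits
since $\Lambda$ is free. Rescaling the $\phi_\mu$ by constants, we get $\kappa=1$, and
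then $\bigoplus_\mu\phi_\mu$ is the required isomorphism.
\end{proof}

\begin{notation}
From now on we fix $P$, choose isomorphisms $F_Q:\cD_P\to\cD_Q$ as in the theorem,
with $F_P$ the identity, and use them to identify every $\cD_Q$ with $\cD=\cD_P$.
Thus each $\cO_Q$ is both a commutative subalgebra of $\cD$ and a left $\cD$-module.
On the weight space $\cO_Q^\lambda$ of that module, $Z$ acts by evaluation at
$\lambda+\rho_Q$.
\end{notation}

\begin{lem}\label{bfunction}
Let $\mu\in\Lambda$ and choose $Q$ with $\mu\in C_Q$.
\begin{enumerate}
\item The right $Z$-module $(V(\mu)\otimes\cD^\mu)^G$ is freely generated by the
function $g\mapsto gv_\mu$ on $\X_Q$. In particular, the subspace $E^\mu=\cO_Q^\mu$ of
$\cD$ is independent of the choice of $Q$.
\item Let $\{f_i\}\subset E^\mu$ and $\{g_i\}\subset E^{-\mu}$ be dual bases for a
nonzero invariant pairing, and set $b_\mu=\sum_ig_if_i\in Z$. Then $b_\mu$ divides
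$s_\mu$, and
\begin{equation}\label{shift}
\sum_ig_i\,z\,f_i=b_\mu\tau_\mu(z)\quad(z\in Z),\qquad\quad
(\cD^{-\mu}E^\mu)^G=Zb_\mu .
\end{equation}
\item If $\re x\in C_Q$, then $b_\mu(x)\ne0$. Consequently, for any choice of
$\eta_Q\in\Lambda_Q^+$, $Q\in\cP$, the $b_{\eta_Q}$ generate the unit ideal of $Z$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\iota\in(V(\mu)\otimes\cD^\mu)^G$. Invariance gives
$\Cas_V\iota=\iota\Cas$, and the image of $\Cas$ in $\cD$ is $\chi|_{\fa^*}\in Z$. So
$\iota s_\mu=\theta\iota=\iota_Q(\pi_Q\iota)$, where $\pi_Q\iota\in\cD^G=Z$. The entries
of $\iota_Q$ are functions on $\X_Q$ and have content $1$. Hence $s_\mu$ divides
$\pi_Q\iota$, and $\iota\in\iota_QZ$.

(2) The first formula in \eqref{shift} is clear, and the second follows from it and
part (1) for $-\mu$. Finally, $s_\mu=\pi_Q\iota_Q\in(\cD^{-\mu}E^\mu)^G$.

(3) By Lemma~\ref{casimir}(2), every factor of $s_\mu(x)$ has positive real part. As
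the chambers cover $\R\Lambda$, the $b_{\eta_Q}$ have no common zero.
\end{proof}

Part (3) is the analogue of the partition of unity in \cite{BBP}, and we exploit it
as is done there and in \cite[Section~3]{LS}. For each $Q$ fix $\eta_Q\in\Lambda$
interior to $C_Q$. As $f$ runs over a basis of $E^{\eta_Q}$, the sets
$\X_{Q,f}=\{f\ne0\}$ form an affine open cover of $\X_Q$, and $\cD(\X_{Q,f})$ is the
Ore localization $\cD[f^{-1}]$. Put $R=\prod_{Q,f}\cD(\X_{Q,f})$.

\begin{thm}\label{structure}
{\rm(1)} The map $M\to R\otimes_\cD M$ is injective for every left $\cD$-module $M$,
and similarly on the right. Thus $R$ is faithfully flat over $\cD$ on both sides.

{\rm(2)} $\cD$ is a simple noetherian domain, and it is Auslander--Gorenstein and
Cohen--Macaulay.
\end{thm}

\begin{proof}
(1) An element of the kernel is killed by a power of each $f$. For large $n$ it is
then killed by each $E^{n\eta_Q}$, and so by each $b_{n\eta_Q}$. By
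Lemma~\ref{bfunction}(3) it is zero. For right modules use
$b_{-n\eta_Q}\in E^{n\eta_Q}\cD$, noting that $-n\eta_Q\in\Lambda^+_{\overline Q}$.
Flatness holds for any Ore localization.

(2) Let $J\ne0$ be an ideal. A nonzero element of $J$ of least order on $\X_Q$
commutes with $\cO_Q$, and so lies in $\cO_Q$. As $J\cap\cO_Q$ is $\g$-stable, $J$
contains $E^\eta$, and hence $b_\eta$, for some $\eta\in\Lambda_Q^+$. This holds for all
$Q$, so $J=\cD$.

The ring $R$ is noetherian of finite global dimension. By faithful flatness $\cD$ is
noetherian, and it has finite injective dimension because
$\Ext^i_\cD(M,\cD)\otimes_\cD R\cong\Ext^i_R(R\otimes_\cD M,R)$ for finitely generated
$M$. The last two properties now follow from the proofs of \cite[Lemma~3.2 and
Theorem~3.3]{LS}. Those proofs use only that $R$ is faithfully flat and that its
factors are localizations at locally ad-nilpotent elements and are the rings of
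differential operators on smooth affine varieties of a common dimension.
\end{proof}

We turn to generators. The closed embedding argument in Step 1 below was used in rank
one by Hsu \cite[Section~3]{Hs}, and Step 3 follows \cite[Theorem~3.8]{LS}.

\begin{thm}\label{generation}
The $\C$-algebra $\cD$ is generated by the subalgebras $\cO_Q$, $Q\in\cP$.
\end{thm}

\begin{proof}
Let $\cB$ be the subalgebra that they generate. It is $G$-stable and contains every
$E^\mu$.

\emph{Step 1: $Z\subseteq\cB$.} Put $Z'=Z\cap\cB$. By \eqref{shift},
$b_\mu\tau_\mu(Z')\subseteq Z'$ for all $\mu$. Fix $Q$, and let $x_1,\dots,x_r$ be the
coordinates on $\fa^*$ dual to the generators of $\Lambda_Q^+$. If
$\lambda\in\Lambda_Q^+$ has $x_i(\lambda)=0$, then
$\eta_Q-\lambda\notin\Lambda^+_{\overline Q}$. So $E^{\eta_Q}$ kills the weight space
$\cO_{\overline Q}^{-\lambda}$ of the module $\cO_{\overline Q}$, and
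$b_{\eta_Q}(-\lambda-\rho_Q)=0$. Thus every $x_i+x_i(\rho_Q)$ divides $b_{\eta_Q}$. On
the region $\re x\in C_Q$ all linear factors of $b_{\eta_Q}$ are bounded away from
zero, by Lemma~\ref{casimir}(2). Hence $|b_{\eta_Q}(x)|\to\infty$ as $x\to\infty$ in
that region. The morphism $(b_{\eta_Q})_Q:\fa^*\to\C^{\cP}$ is therefore proper in the
classical topology, and so finite. It follows that $Z'$ is finitely generated and that
$\fa^*\to\Spec Z'$ is finite.

Let $x\in\fa^*$ and choose $Q$ with $\re x\in C_Q$. Suppose that $z(x)=z(y)$ for all
$z\in Z'$. For $\eta\in\Lambda_Q^+$ we have $b_\eta(y)=b_\eta(x)\ne0$, and so
$z(x+\eta)=z(y+\eta)$. By Zariski density, every $z\in Z'$ is invariant under
translation by $y-x$, and finiteness forces $y=x$. Suppose next that a directional
derivative $\partial$ satisfies $(\partial z)(x)=0$ for all $z\in Z'$. Then
\[
0=\partial\bigl(b_\eta\tau_\eta(z)\bigr)(x)=b_\eta(x)\,(\partial z)(x+\eta),
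\]
so $\partial Z'=0$ and $\partial=0$. A finite morphism that is injective on points and
on tangent vectors is a closed embedding. Hence $Z'=Z$.

\emph{Step 2: $\cB$ contains the image of $\g$.} Let $\varpi_1,\dots,\varpi_r$ generate
$\Lambda_P^+$. For each $i$ take dual bases $\{f_k\}\subset E^{\varpi_i}$ and
$\{g_k\}\subset E^{-\varpi_i}$ and set
\[
\beta_i=\sum_kf_kg_k\in Z\smallsetminus\{0\},\qquad
t_i(\xi)=\sum_k[\xi,f_k]g_k\in\cB\quad(\xi\in\g).
\]
Choose highest weight vectors $u_i\in\cO_P^{\varpi_i}$. For
$\lambda=\sum\lambda_i\varpi_i\in\Lambda_P^+$, the function
$u^\lambda=\prod u_i^{\lambda_i}$ is a highest weight vector of $\cO_P^\lambda$. When
$\lambda_i>0$, the $G$-map
\[
\cO_P^\lambda\to\cO_P^{\varpi_i}\otimes\cO_P^{\lambda-\varpi_i},\qquad
u\mapsto\sum_kf_k\otimes g_k(u),
\]
sends $u^\lambda$ to a multiple of $u_i\otimes u^{\lambda-\varpi_i}$. Multiplying out
shows that the multiple is $\beta_i(\lambda+\rho_P)$. So
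$t_i(\xi)(u^\lambda)=\beta_i(\lambda+\rho_P)\,\xi(u_i)u^{\lambda-\varpi_i}$. Let
$h_i\in Z$ act on $\cO_P^\lambda$ by $\lambda_i$. By the Leibniz rule, the two sides of
\[
\xi\prod_j\beta_j=\sum_it_i(\xi)\,h_i\prod_{j\ne i}\beta_j
\]
agree on every $u^\lambda$. Both depend equivariantly on $\xi$, so they agree on $\cO_P$
and are equal.

Thus the ideal $I=\{z\in Z:z\g\subseteq\cB\}$ contains some $z\ne0$. For dual bases of
$E^\eta$ and $E^{-\eta}$ we have
\[
\sum_kg_k(z\xi)f_k=b_\eta\tau_\eta(z)\,\xi+\tau_\eta(z)\sum_kg_k[\xi,f_k],
\]
and so $b_\eta\tau_\eta(z)\in I$ for all $\eta\in\Lambda$. If $\re x\in C_Q$, some
$\eta\in\Lambda_Q^+$ has $z(x+\eta)\ne0$, and then $b_\eta\tau_\eta(z)$ does not vanish at
$x$. Hence $I=Z$.

\emph{Step 3.} Let $N\subset\cD$ be a finite dimensional $G$-submodule. Since $\X_Q$ is
homogeneous, $\cD(\X_{Q,f})=\cO_Q[f^{-1}]\,U(\g)$. So $f^nN\subseteq\cB$ for large $n$. By
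$G$-stability $E^{n\eta_Q}N\subseteq\cB$, whence $b_{n\eta_Q}N\subseteq\cB$ for all $Q$.
Lemma~\ref{bfunction}(3) and Step 1 give $N\subseteq\cB$.
\end{proof}

\begin{rem}\label{borel}
Let $L=H$. The automorphisms $F_w$ of \cite{BBP} are $G$-linear, preserve $Z$ and
permute the weight spaces through $W$ \cite[Proposition~2.9]{LS}. By
Lemma~\ref{bfunction}(1) they permute the $E^\mu$ in the same way. So the $\cO_Q$ are the
algebras $F_w(\cO(G/U))$, and Theorem~\ref{generation} proves the conjecture following
\cite[Theorem~3.8]{LS}. The formula of \cite{BBP} recalled in
\cite[Proposition~2.9(4)]{LS} becomes, up to a scalar,
\[
b_\mu(x)=\prod_{\alpha}\ \prod_{k=1}^{\langle\mu,\alpha^\vee\rangle}
\bigl(\langle x,\alpha^\vee\rangle+k\bigr),
\]
where $\alpha$ runs over the roots with $\langle\mu,\alpha^\vee\rangle>0$.

Two opposite subalgebras do not always generate $\cD$. For $G=\operatorname{Sp}(4)$, some
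chamber $C_Q$ meets $C_P\cup C_{\overline P}$ only in $0$. The constants in the module
$\cO_Q$ are then stable under $\cO_P$ and $\cO_{\overline P}$, but not under $\cD$.
\end{rem}

\section{The $\cD(\X_P)$-module $\coh^*(\X_P,\cO_{\X_P})$}\label{cohom}

Both modules in Theorem~\ref{intro-cohom} are locally finite over $\g$, and we begin by
classifying all $\cD$-modules with this property.

\begin{prop}\label{equivariant}
The $\cD$-modules $\cO_Q$, $Q\in\cP$, are simple and pairwise nonisomorphic. Every
$\cD$-module $M$ that is locally finite over $\g$ is a direct sum of copies of them. The
multiplicity of $\cO_Q$ is the dimension of the subspace of $M^\g$ killed by
$\fm_{\rho_Q}$.
\end{prop}

\begin{proof}
A nonzero submodule of $\cO_Q$ is $\g$-stable and so contains some $\cO_Q^\eta$. It then
contains the constant $\sum_ig_i(f_i)=b_\eta(\rho_Q)$, which is nonzero by
Lemma~\ref{bfunction}(3). So $\cO_Q$ is simple. On $\cO_Q^\g=\C$ the ring $Z$ acts by
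evaluation at $\rho_Q$, and these points are distinct. This distinguishes the $\cO_Q$ and
will give the multiplicities.

Since $G$ is simply connected, the $\g$-action on $M$ integrates to a $G$-action
compatible with that on $\cD$. So $\cM_Q=\cO_{\X_Q}\otimes_{\cO_Q}M$ is a $G$-equivariant
$\cD_{\X_Q}$-module. As an equivariant $\cO_{\X_Q}$-module, it is induced from the
representation of $[Q,Q]$ on its fibre at the base point. The Lie algebra of $[Q,Q]$ acts
by vector fields vanishing at that point, and so acts trivially on the fibre. As $[Q,Q]$
is connected, the representation is trivial. Thus $\cM_Q$ is freely generated by invariant
sections. These are killed by $\g$, and hence by all local vector fields. Therefore
$\coh^0(\X_Q,\cM_Q)$ is a direct sum of copies of $\cO_Q$. By Theorem~\ref{structure}(1),
$M$ embeds in the semisimple module $\bigoplus_Q\coh^0(\X_Q,\cM_Q)$.
\end{proof}

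\begin{thm}\label{cohomX}
{\rm(1)} $\coh^i(\X_P,\cO_{\X_P})\cong\bigoplus_{\ell(P,Q)=i}\cO_Q$ as $\cD$-modules.

{\rm(2)} For any ideal $\fq$ of $Z$, applying operators to the constant function $1$ gives
a weight preserving isomorphism
\[
\cD/(\cD\g+\cD\fq)\ \cong\ \bigoplus\{\cO_Q:\fq\subseteq\fm_{\rho_Q}\}.
\]
In particular, $\cD/\cD\g\cong\bigoplus_{Q\in\cP}\cO_Q\cong\coh^*(\X_P,\cO_{\X_P})$.
\end{thm}

\begin{proof}
(1) The subspace killed by $\fm_{\rho_Q}$ is $\coh^i(G/P,\cL(\rho_Q-\rho_P))$. By
\eqref{bott} this is the trivial $G$-module if $i=\ell(P,Q)$ and zero otherwise. Apply
Proposition~\ref{equivariant}.

(2) On $\cD/\cD\g$ the left action of $\g$ is the adjoint one, so the proposition applies.
Since $\Hom_\cD(\cD/\cD\g,\cO_Q)=\cO_Q^\g=\C$, each $\cO_Q$ occurs exactly once. This proves
the case $\fq=0$. In general, the image of $\cD\fq$ in $\bigoplus_Q\cO_Q$ is generated by the
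vectors $(z(\rho_Q))_Q$ with $z\in\fq$. It is therefore the sum of the $\cO_Q$ with
$\fq\not\subseteq\fm_{\rho_Q}$.
\end{proof}

The case $\fq=\fm_{\rho_P}$ extends \cite[Proposition~1.3]{LS} to $\X_P$.

\section{Differential operators on horospherical spaces}\label{horo}

Throughout this section $\Y=G/S$, where $[P,P]\subseteq S\subseteq P$. Recall that
$T=S/[P,P]\subseteq A$ and that $\Xi\subseteq\Lambda$ is the character group of $A/T$. Put
\[
\Pi=\rho_P+\C\Xi\subseteq\fa^*,
\]
and let $\fq\subset Z$ be the ideal of $\Pi$. The map $\Y\to G/P$ is a principal
$A/T$-bundle, so the local description in Section~\ref{prelim} gives
\[
\cD^T=\bigoplus_{\mu\in\Xi}\coh^0(G/P,\cE^\mu),\qquad
\cD(\Y)=\bigoplus_{\mu\in\Xi}\coh^0(G/P,\cE^\mu/\cE^\mu\fq).
\]
The restriction map $\psi:\cD^T\to\cD(\Y)$ is the obvious one. To transfer
Theorem~\ref{cohomX} to $\Y$ we will show that $\psi$ is surjective. The sheaves $\cE^\mu$
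can have higher cohomology when $\mu\ne0$, and the next lemma is our substitute for
vanishing.

\begin{lem}\label{special}
Let $\mu\in\Lambda$, $x\in\fa^*$ and $Q\in\cP$.
\begin{enumerate}
\item Some element of $\cD^\mu$, viewed as an operator on $\X_Q$, does not vanish at $x$.
\item If $d\in\cD^\mu$ vanishes at $x$ as an operator on $\X_Q$, then $d\in\cD^\mu\fm_x$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By \eqref{local}, left multiplication by a nonzero homogeneous function preserves
nonvanishing. So we may assume that $\mu=-\eta$ with $\eta\in\Lambda_Q^+$. Let
$f_1,\dots,f_n$ be a basis of $E^\eta$, and let $\mathbf Z\subset\tg_Q$ be the zero scheme of
$f_1$. Consider the finitely generated right $\cU$-module $N=\cD^\eta/f_1\cD^0$. By
Lemma~\ref{basic}(4),
\[
\gr N\ \subseteq\ \coh^0(\tg_Q,\cL(\eta))/f_1\cO(\tg_Q)\ \subseteq\
\coh^0(\mathbf Z,\cL(\eta)),
\]
so the associated variety of $N$ lies in $m(\mathbf Z)$. Now $m$ is generically finite on
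$T^*(G/Q)=m^{-1}(\g^*\times0)$, which meets $\mathbf Z$ in a proper closed subset. Hence
there is a point $p\in m(T^*(G/Q))$ outside $m(\mathbf Z)$.

Let $J=\{a\in\cU:f_ja\in f_1\cD^0\text{ for all }j\}$. Then $\cU/J$ embeds in $N^n$, so its
associated variety misses $p$. Choose $a\in J$ whose principal symbol $\sigma$ does not
vanish at $p$. Then $\sigma\circ m$ is nonzero on $T^*(G/Q)$, and its restriction to
$T^*\Omega$ is the principal symbol of $\widehat a(x)$. So $a$ does not vanish at $x$. Write
$f_ja=f_1a_j$ with $a_j\in\cD^0$. The rational operator $d=f_1^{-1}a$ equals $f_j^{-1}a_j$ for
every $j$. As the $f_j$ have no common zero on $\X_Q$, we have $d\in\cD^{-\eta}$. Since
$f_1d=a$, it does not vanish at $x$.

(2) A complex vector space is not a finite union of proper subspaces. So by (1) there is
$e\in\cD^{-\mu}$ that is nonvanishing at $x+\mu$ on every $\X_{Q'}$, $Q'\in\cP$. The product
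$ed\in\cD^0$ vanishes at $x$ on $\X_Q$, and so $ed\in\cD^0\fm_x$ by Lemma~\ref{basic}(4). Thus
$ed$ vanishes at $x$ on every $\X_{Q'}$, and by \eqref{local} so does $d$. As the $\X_{Q',f}$
are affine, this means that $d\in R\fm_x$. Now apply Theorem~\ref{structure}(1) to
$\cD/\cD\fm_x$.
\end{proof}

\begin{lem}\label{finite}
There is a finite set $\Phi\subset\Xi$ such that
$\cD^\mu=\sum_{\nu\in\Phi}\cD^\nu E^{\mu-\nu}$ for all $\mu\in\Xi$.
\end{lem}

\begin{proof}
It suffices to treat the $\mu$ in one chamber $C_Q$. Let $\gamma_1,\dots,\gamma_s$ generate
the monoid $\Gamma=\Xi\cap C_Q$. Each $\cL(-\gamma_i)$ is a subbundle of the trivial bundle
with fibre $V(\gamma_i)$. So the total space of $\bigoplus_i\cL(-\gamma_i)$ over $\tg_Q$ is
proper over $\g^*\times\fa^*\times\prod_iV(\gamma_i)$. Taking global functions shows that
$\bigoplus_{\mu\in\Gamma}\coh^0(\tg_Q,\cL(\mu))$ is a finitely generated module over the
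noetherian ring $\gr\cU\otimes\bigoplus_{\gamma\in\Gamma}E^\gamma$. The same is true of its
submodule $\bigoplus_{\mu\in\Gamma}\gr\cD_Q^\mu$. Let $\Phi$ contain the weights of a finite
set of homogeneous generators, and use induction on the order.
\end{proof}

\begin{thm}\label{surj}
The map $\psi:\cD^T\to\cD(\Y)$ is surjective, with kernel $\cD^T\fq$. The ring $\cD(\Y)$ is a
finitely generated noetherian domain.
\end{thm}

\begin{proof}
Fix $\mu\in\Xi$ and an irreducible $G$-module. Let $N$ and $N'$ be the corresponding isotypic
components of $\cD^\mu/\cD^\mu\fq$ and $\cD(\Y)^\mu$. These are right modules over
$\cO(\Pi)=Z/\fq$. The first is finitely generated, by Lemma~\ref{basic}(1), and the second
embeds in the free module $\cF=t^\mu(\cD(\Omega)\otimes\cO(\Pi))$. By Lemma~\ref{special}(2),
the map $N\to\cF$ is injective modulo every maximal ideal. Locally, therefore, a minimal set of
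generators of $N$ maps to part of a basis of $\cF$. So $N\to\cF$ is injective with torsion-free
cokernel, and $N'/N$ is torsion-free.

On the other hand, let $d\in\cD(\Y)^\mu$. Lemma~\ref{basic}(4) gives $\cD(\Y)^0=\psi(\cD^0)$,
and so
\[
d\,\psi(b_\mu)=\sum_i\bigl(d\,\psi(g_i)\bigr)\psi(f_i)\in\psi(\cD^\mu).
\]
By Lemma~\ref{casimir}(2), each factor of $b_\mu$ is nonconstant on the line
$\rho_P+\C\mu\subseteq\Pi$. Hence $b_\mu\notin\fq$ and $N'/N$ is torsion. Thus $N=N'$.

The ring $\cD^T$ is a bimodule direct summand of the noetherian ring $\cD$, so it is
noetherian. It is finitely generated by Lemmas~\ref{finite} and~\ref{basic}(1), since each
algebra $\bigoplus_{\gamma\in\Xi\cap C_Q}E^\gamma$ is finitely generated.
\end{proof}

\begin{rem}
The authors of \cite{LS} ask when the restriction map from operators on $G/U$ to operators on
an S-variety $\overline\Y_\Gamma$ is surjective. Taking $L=H$ in Theorem~\ref{surj} shows that
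this is so whenever $\Gamma=\Z\Gamma\cap\Lambda_P^+$ contains a regular weight. This accounts for
the cases $\mathfrak{sl}(2)$ and $\mathfrak{sl}(3)$ of \cite[Proposition~1.6]{LS}. In the other
cases of that result, surjectivity is restored by using $\X_P$ in place of $G/U$.
\end{rem}

We can now prove the main theorem. Set
$N_Q=\bigoplus\{\cO_Q^\lambda:\lambda+\rho_Q\in\rho_P+\Xi\}$.

\begin{thm}\label{cohomY}
Each $N_Q$ is a $\cD(\Y)$-module, and the nonzero $N_Q$ are simple and pairwise nonisomorphic.
As $\cD(\Y)$-modules,
\[
\coh^i(\Y,\cO_\Y)\cong\bigoplus_{\ell(P,Q)=i}N_Q
\qquad\text{and}\qquad
\cD(\Y)/\cD(\Y)\g\cong\bigoplus_{\rho_Q\in\Pi}\cO_Q^T .
\]
\end{thm}

\begin{proof}
The group $\coh^i(\Y,\cO_\Y)=\bigoplus_{\lambda\in\Xi}\coh^i(G/P,\cL(\lambda))$ is the sum of the
$Z$-eigenspaces of $\coh^i(\X_P,\cO_{\X_P})$ for the points of $\rho_P+\Xi$. The ring $\cD^T$ acts
on it through $\psi$, since it does so on the sheaf $\bigoplus_{\lambda\in\Xi}\cL(\lambda)$.
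Theorem~\ref{cohomX}(1) now gives the first isomorphism over $\cD^T$. Since $\psi$ is surjective,
it is a decomposition into $\cD(\Y)$-modules.

As $Z\subset\cD^T$, a nonzero submodule of $N_Q$ contains a nonzero homogeneous element $v$. We have
$\cD v=\cO_Q$, and comparing weights gives $\cD^Tv=N_Q$. The eigenvalues of $Z$ on $N_Q$ lie in the
interior of $C_Q$, so the nonzero $N_Q$ are pairwise nonisomorphic. Finally, by
Theorem~\ref{surj}, $\cD(\Y)/\cD(\Y)\g$ is the part of $\cD/(\cD\g+\cD\fq)$ with weights in $\Xi$.
Apply Theorem~\ref{cohomX}(2).
\end{proof}

\begin{rem}\label{sharp}
(1) The two modules in the theorem can differ. For the punctured cone over the twisted cubic,
$G=\SL(2)$ and $\Xi=3\Lambda$. The space of $G$-invariants then has dimension $1$ in
$\coh^*(\Y,\cO_\Y)$ and dimension $2$ in $\cD(\Y)/\cD(\Y)\g$.

(2) Semisimplicity fails for general quasi-affine homogeneous spaces. Let $G=\SL(2)^6$ act on
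$V=(\C^2)^6$, and let $S$ be a general three dimensional subgroup of $U\cong\C^6$. Then
$\cO(V)^S=(\cO(G/S)\otimes\cO(V))^G$ is the Cox ring of a smooth cubic surface \cite{Mu}. So the
homogeneous coordinate ring of that surface is a direct summand of $\cO(G/S)\otimes\cO(V)$. It is
not simple over its ring of differential operators \cite{Ma}, whereas this property passes to
summands \cite[Proposition~3.1]{Sm}. Hence $\cO(G/S)$ is not a simple $\cD(G/S)$-module. Being a
domain, it is indecomposable, and so it is not semisimple.
\end{rem}

\section{Simplicity and rings of invariants}\label{simple}

We keep the notation of the last section and assume that $\Y$ is quasi-affine; equivalently, $\Xi$
meets the interior of $C_P$. The module $\cO(\Y)=N_P$ is then simple and faithful, and we ask
whether the ring $\cD(\Y)$ is simple. For $x\in\Pi$ put
\[
\Xi_x=\{\mu\in\Xi:b_\mu(x)\ne0\}.
\]

\begin{thm}\label{criterion}
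Let $\Y$ be quasi-affine. Then $\cD(\Y)$ is simple if and only if $\Xi_x$ is Zariski dense in
$\C\Xi$ for every $x\in\Pi$. This is the case if $\rho_P\in\Q\Xi$, that is, if the canonical bundle
of $\Y$ has finite order.
\end{thm}

\begin{proof}
Suppose that every $\Xi_x$ is dense, and let $J\ne0$ be an ideal. As in the proof of
Theorem~\ref{structure}, $J$ contains $\psi(b_\eta)$ for some $\eta\in\Xi\cap C_P$. This is a nonzero
element $z$ of $\cO(\Pi)$. By \eqref{shift}, $J$ contains $b_\mu\tau_\mu(z)$ for all $\mu\in\Xi$. By
density these have no common zero on $\Pi$, so $1\in J$.

Conversely, suppose that $\Xi_x$ is not dense, and consider the graded left ideal
\[
I=\cD^T\fm_x+\sum_{\mu\in\Xi\smallsetminus\Xi_x}\cD^TE^\mu .
\]
By \eqref{shift}, $I^G\subseteq\fm_x$, and by Theorem~\ref{surj}, $I$ contains the kernel of $\psi$.
So $M=\cD^T/I$ is a nonzero $\cD(\Y)$-module. On its weight $\mu$ part $Z$ acts by evaluation at
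$x+\mu$. By Lemma~\ref{finite}, that part is zero unless $\mu\in\Phi+\Xi_x$. This set is not dense,
so some nonzero element of $\cO(\Pi)$ kills $M$, and $\cD(\Y)$ is not simple.

The Picard group of $\Y$ is $\Lambda/\Xi$ and its canonical class is $-2\rho_P$. If
$\rho_P\in\Q\Xi$, then $\Pi=\C\Xi$. The space $\R\Xi$ is covered by those cones $C_Q\cap\R\Xi$ that
have nonempty interior in it. If $\re x$ lies in such a cone, then $\Xi_x$ contains the dense set
$\Xi\cap C_Q$, by Lemma~\ref{bfunction}(3).
\end{proof}

We do not give a closed formula for $b_\mu$ in general, but for $L=H$ Remark~\ref{borel} makes the
criterion explicit. It can fail even for a highest weight variety. Take $G=\SL(3)\times\SL(2)$ and
$\Xi=\Z\gamma$, where $\gamma=(1,1;4)$ in the basis of fundamental weights. Let
$x=\rho_P-\gamma/2=(\frac12,\frac12;-1)$. For $n>0$, the positive root of $\SL(2)$ gives
$b_{n\gamma}(x)=0$ and the lowest root of $\SL(3)$ gives $b_{-n\gamma}(x)=0$. So $\Xi_x=\{0\}$.

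In our last example the failure of simplicity is already visible in cohomology, and $\cO(\Y)$ is a
ring of invariants.

\begin{thm}\label{counter}
Let $V=(\C^2)^7$, with elements $(v_1,\dots,v_4,w_1,w_2,w_3)$, and let
$(g,t_1,t_2,t_3)\in K=\SL(2)\times(\C^\times)^3$ act by
\[
v_i\mapsto t_1t_2^2t_3^2\,gv_i\quad(i\le3),\qquad
v_4\mapsto t_2t_3\,gv_4,\qquad w_j\mapsto t_j^{-1}w_j .
\]
Then $\cD(\cO(V)^K)$ has a one dimensional module, and so is not simple.
\end{thm}

\begin{proof}
Take $G=\SL(3)\times\SL(2)^3$ and $L=H$. In the basis of fundamental weights, let
\[
\Xi=\{(a,b;\ a+2b,\ 3a+4b,\ 3a+4b):a,b\in\Z\}.
\]
This lattice contains a regular dominant weight, so the corresponding space $\Y$ is quasi-affine and
is open in $\Spec\cO(\Y)$.

We first show that $\cO(\Y)\cong\cO(V)^K$. The functions on the basic affine space of $\SL(3)$ form
the ring $\C[u_1,u_2,u_3,y_1,y_2,y_3]/(\sum u_iy_i)$, where the $u_i$ have weight $(1,0)$ and the
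$y_i$ have weight $(0,1)$. By the fundamental theorems for $\SL(2)$, this ring is identified with
$\cO((\C^2)^4)^{\SL(2)}$ by
\[
u_i=\det(v_i,v_4),\quad y_1=\det(v_2,v_3),\quad y_2=\det(v_3,v_1),\quad y_3=\det(v_1,v_2).
\]
The functions of weight $(a,b)$ are those of degree $d=a$ in $v_4$ and of total degree $e=a+2b$ in
$v_1,v_2,v_3$. Each factor $\SL(2)$ of $G$ contributes the polynomial functions of one vector $w_j$.
So $\cO(\Y)$ is spanned by the $\SL(2)$-invariants whose degrees in $w_1,w_2,w_3$ are $e$, $d+2e$
and $d+2e$. These span $\cO(V)^K$.

Consequently $\cD(\cO(V)^K)$ acts on $\coh^3(\Y,\cO_\Y)$, and it suffices to prove that this group is
one dimensional. Let $\mathbf B$ be the flag variety of $\SL(3)$, and write $e=a+2b$ and
$c=3a+4b=2(a+b)+e$. By the K\"unneth formula,
\[
\coh^*(\Y,\cO_\Y)=\bigoplus_{a,b\in\Z}\coh^*(\mathbf B,\cL(a,b))\otimes
\coh^*(\mathbb P^1,\cO(e))\otimes\coh^*(\mathbb P^1,\cO(c))^{\otimes2}.
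\]
By the Borel--Weil--Bott theorem, the first factor is nonzero exactly when $a+1$, $b+1$ and $a+b+2$
are all nonzero. Its degree $k$ is then the number of these integers that are negative. Thus
$k\le1$ implies $a+b\ge-1$, while $k\ge2$ implies $a+b\le-3$. Consider a nonzero summand of total
degree $3$. Then $c\ne-1$.

Suppose that $c\ge0$. Then $k\ge2$, so $e=c-2(a+b)>0$ and the second factor has degree $0$. Hence
$k=3$ and $a,b\le-2$, which contradicts $c\ge0$.

So $c\le-2$, the last factor has degree $2$, and $k\le1$. If $k=0$, then $a,b\ge0$, contradicting
$c\le-2$. Hence $k=1$ and $e\ge0$. Now $-2\ge c=2(a+b)+e\ge-2$ forces $a+b=-1$ and $e=0$, that is,
$(a,b)=(-2,1)$. This weight is the negative of a simple root, so $\coh^1(\mathbf B,\cL(-2,1))=\C$.
Therefore
\[
\coh^3(\Y,\cO_\Y)=\coh^1(\mathbf B,\cL(-2,1))\otimes\coh^0(\mathbb P^1,\cO)\otimes
\coh^1(\mathbb P^1,\cO(-2))^{\otimes2}=\C .
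\]
The annihilator of this module is an ideal of codimension one in an infinite dimensional algebra.
\end{proof}

\begin{rem}
The theorem also disproves \cite[Conjecture~1.2]{SV}, which predicts that simplicity of the ring of
differential operators passes to direct summands. The ring $\cO(V)^K$ above is not
$\Q$-Gorenstein, and by Theorem~\ref{criterion} no example of the form $\cO(\Y)$ can be. Our results
leave open whether $\cD(\cO(V)^K)$ is simple whenever $K$ is semisimple.
\end{rem}

\end{document}
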